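\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\BQ}{\mathbb Q}
\newcommand{\BR}{\mathbb R}
\newcommand{\BC}{\mathbb C}
\newcommand{\BP}{\mathbb P}
\newcommand{\BB}{\mathbb B}
\newcommand{\CX}{\mathcal X}
\newcommand{\CO}{\mathcal O}
\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}
\newcommand{\CU}{\mathcal U}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\gr}{\mathrm{gr}}
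\newcommand{\pt}{\mathrm{pt}}
\newcommand{\sH}{\mathsf H}
\newcommand{\one}{\mathbf 1}
\newcommand{\lra}{\longrightarrow}
\newcommand{\tw}[1]{\langle #1\rangle}

\begin{document}
\title{Height pairings for algebraic cycles on\\ products of threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Beilinson--Bloch height pairing over a number field depends on the conjecture that homologically trivial cycles have flat extensions to regular models. We prove this conjecture for the product of any curve and any threefold, and for the product of a hypersurface in $\BP^4$ with any number of curves, surfaces, and abelian varieties. On an arbitrary product of threefolds, we prove it in codimension two, in dimension one, and for smash-nilpotent cycles of every codimension. No hypothesis on the reduction is needed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

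Let $K$ be a number field, and let $X$ be a smooth projective variety of dimension $n$ over $K$. Write $\Ch^i(X)$ for the Chow group with rational coefficients and $\Ch^i(X)^0$ for its homologically trivial part. The height pairing
$$\tw{\cdot,\cdot}_\BB:\Ch^i(X)^0\times \Ch^{n+1-i}(X)^0\lra \BR$$
of Beilinson \cite{Be} and Bloch \cite{Bl} rests on a conjecture: every $\alpha\in\Ch^i(X)^0$ has a \emph{flat} extension to a regular model, that is, an extension orthogonal to all vertical cycles. Zhang \cite{Zh21} proved this for the product of a curve and a surface with strictly semistable models. The purpose of this paper is to allow factors of dimension three, any number of factors, and arbitrary reduction. The results, collected in Theorem \ref{thm-main}, are of two kinds.

First, we prove the conjecture for all homologically trivial cycles when
\begin{enumerate}
\item $X=C\times T$, where $C$ is any curve and $T$ is any threefold; or
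\item $X=T\times V$, where $V$ is any product of curves, surfaces, and abelian varieties, and $T$ is a smooth hypersurface in $\BP^4$. More generally, $T$ may be a smooth ample divisor in a smooth projective toric fourfold, or a cyclic cover of $\BP^3$ branched along a smooth surface.
\end{enumerate}

Second, let $X$ be an arbitrary product of varieties of dimension at most three and of abelian varieties. We prove the conjecture for $i\le 2$ and for $i\ge n-1$, so that the pairing between cycles of codimension two and cycles of dimension one is unconditional. In every codimension, we prove it for smash-nilpotent cycles and for cycles on a finite-dimensional summand of the motive. By the conjectures of Voevodsky \cite{Vo} and Kimura \cite{Ki}, each of these two classes should be all of $\Ch^i(X)^0$.

We do not prove the conjecture in general. The first cases left open are codimension two on an arbitrary fourfold, and codimension three on the product of a surface and an arbitrary threefold. Remark \ref{rem-left} describes what is missing in the latter case.

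Before \cite{Zh21}, Gross and Schoen \cite{GS} treated triple products of curves, and K\"unnemann \cite{Ku98a,Ku98b} treated abelian varieties and varieties uniformized by Drinfeld spaces. The general method, due to Bloch--Gillet--Soul\'e \cite{BGS}, K\"unnemann, and Zhang \cite{Zh22}, derives flat extensions from Grothendieck's standard conjectures for the strata of a semistable fiber. Kahn \cite{Ka} studied the functoriality of flat extensions over function fields. For the products considered here, the strata involve arbitrary threefolds in characteristic $p$, and the standard conjectures are not available. Neither is the weight--monodromy conjecture for an arbitrary threefold; see \cite{It} for special cases. We apply the argument of \cite{BGS} to one factor at a time, modulo numerical equivalence, and pass to products by Ayoub's K\"unneth formula for nearby motives \cite{Ay14}.

The paper is organized as follows. In \S2, we prove the Hodge index statements that we need in characteristic $p$. In \S3, we attach to a cycle an obstruction to flat extension which does not depend on a model. In \S4--5, we compute the nearby motive of a threefold and show that the obstruction vanishes in the cases above. In \S6, we deduce the main theorem and construct the height pairings.

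\section{Hodge index inequalities}

In this section, $k$ is the algebraic closure of a finite field, and varieties are smooth, projective, and connected. We fix a prime $\ell$ invertible in $k$, write $H^*$ for $\ell$-adic cohomology, and omit Tate twists. Let $A^*(Z)\subset H^{2*}(Z)$ be the $\BQ$-algebra of algebraic classes, and let $\bar A^*(Z)$ be its quotient by numerical equivalence. Classes of top degree are identified with their degrees.

We will deduce a sign from Deligne's hard Lefschetz theorem \cite{De} by means of a projective bundle, in the spirit of Bloch and Gieseker \cite{BG}.

\begin{lem}\label{lem-eigen}
Let $\eta_1,\eta_2$ be ample rational divisor classes on a variety $P$ of dimension $d$. Let $\lambda\in\bar\BQ_\ell$ generate an imaginary quadratic field. If $e\in H^{d-1}(P)\otimes\bar\BQ_\ell$ satisfies
$$\eta_2e=\lambda\eta_1e,\qquad \eta_1^2e=0,$$
then $e=0$.
\end{lem}

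\begin{proof}
On a variety of dimension $g$, a product of $r$ ample classes is injective on $H^{g-r}$. Indeed, up to a scalar it is the composite of three bijections: the restriction to a smooth complete intersection of multiples of the first $r-1$ classes, the Lefschetz operator of the last class, and the Gysin map.

Let $\Sigma=\{a+b\lambda: a,b\in\BQ_{>0}\}$. For $c=a+b\lambda\in\Sigma$, the class $\eta(c)=a\eta_1+b\eta_2$ is ample, and
$$\eta(c)e=c\,\eta_1e,\qquad \eta(c)\eta(c')e=0.$$
An $r\times r$ matrix $(c_{ij})$ with entries in $\Sigma$ gives ample classes $\theta_i=\sum_jp_j^*\eta(c_{ij})$ on $P^r$, and
$$\theta_1\cdots\theta_r\cdot e^{\boxtimes r}=\mathrm{per}(c_{ij})\,(\eta_1e)^{\boxtimes r},$$
where $\mathrm{per}$ is the permanent. So it suffices to find such a matrix with permanent zero.

Embed $\BQ(\lambda)$ in $\BC$. After division by $1+\lambda$, the set $\Sigma$ becomes the intersection of $\BQ(\lambda)$ with an open cone containing $1$. Take $r\ge3$ so large that $\exp(\pi\sqrt{-1}/r)$ lies in this cone. Choose $c_2,\dots,c_r\in\BQ(\lambda)$ close to this number. Then $c_1=-1/(c_2\cdots c_r)$ is close to it as well. Consider the matrix with $1$ on the diagonal, $c_j$ in position $(j,j+1)$ modulo $r$, and $\epsilon$ elsewhere. For $\epsilon=0$, its permanent is $1+c_1\cdots c_r=0$. The permanent is an affine function of $c_1$, with nonzero slope at $\epsilon=0$. Hence, for a small rational $\epsilon>0$, a small change of $c_1$ within $\BQ(\lambda)$ makes it vanish again. Now all the entries lie in the cone.
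\end{proof}

We will use the following fact twice. If $L$ is an ample divisor on $Z$ and $y\in A^j(Z)$ with $j>0$, then there are vector bundles $E$ of arbitrarily large rank with
\begin{equation}\label{eq-bundle}
\ch(E)\in cy+\BQ[L],\qquad c\ne0.
\end{equation}
To see this, write a nonzero multiple of $y$ as $\ch(E_1)-\ch(E_2)$, and add to $E_1$ the kernel of a surjection $\CO(-aL)^{b}\to E_2$.

\begin{prop}\label{prop-sign}
Let $Z$ have dimension $2m$, let $L$ be ample, and let $z\in A^m(Z)$ satisfy $Lz=0$. Then $(-1)^mz^2\ge0$.
\end{prop}

\begin{proof}
We may assume $m\ge1$. Let $Z'=(\BP^1\times\BP^1)^m$. Let $L'$ be the sum of the $2m$ point classes, and let $z'$ be the exterior product of the differences of the two rulings. Then $L'z'=0$ and $z'^2=(-2)^m$. Suppose that $z^2$ and $z'^2$ have opposite signs.

Put $\zeta=z\boxtimes z'$. Since $L\zeta=L'\zeta=0$, the space $\mathcal R=\BQ[L,L']+\BQ\zeta$ is a subring of $A^*(Z\times Z')$. Take $E$ of rank greater than $m$ as in \eqref{eq-bundle}, for $\zeta$ and $L+L'$. Its Segre classes lie in $\mathcal R$, and $\zeta\cdot s_{2m}(E)$ is a nonzero multiple of $\zeta^2\neq0$. Let $\pi:Q=\BP(E)\to Z\times Z'$, with tautological class $\xi$. Let $\mathcal D$ be the rational span of $L,L',\xi$, and fix a very ample $\eta\in\mathcal D$. Let $P\subset Q$ be a smooth complete intersection of members of $|\eta|$, of dimension $2m+1$. Then $H^j(P)=H^j(Q)$ for $j\le2m$.

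Let $\Pi$ be the rational plane spanned by $z$ and $z'$. For $D\in\mathcal D$, define a symmetric form on $\Pi$ by
$$q_D(w,w')=\int_PDww'.$$
If $w\in\Pi$, if $f$ is a polynomial in $\mathcal D$, and if $a\in H^j(Z\times Z')$, then
$$\int_Qwfa=\int_{Z\times Z'}w\,\pi_*(f)\,a,\qquad \pi_*f\in\mathcal R.$$
The space $w\mathcal R$ vanishes in cohomological degrees above $6m$. In degree $6m$, it lies in the span of $z\boxtimes\pt$ and $\pt\boxtimes z'$. Thus the integral is zero for $j<2m$. For $j=2m$, it is a combination of two fixed linear forms in $a$, and these two forms are independent on $\Pi$. By Poincar\'e duality on $P$, we obtain two statements, which remain valid after extending scalars to $\bar\BQ_\ell$:
\begin{enumerate}
\item $DD'w=0$ on $P$ for all $D,D'\in\mathcal D$;
\item $Dw=0$ on $P$ whenever $q_D(w,\Pi)=0$.
\end{enumerate}

The class $z\cdot z$ on $Q$ is $z^2$ times a fiber of $Q\to Z$. So $q_\eta(z,z)$ and $q_{L'}(z,z)$ are positive multiples of $z^2$. Likewise, $q_\eta(z',z')$ and $q_L(z',z')$ are positive multiples of $z'^2$. Also $q_L(z,\cdot)=0$ and $q_{L'}(z',\cdot)=0$, while $q_\xi(z,z')$ is a nonzero multiple of $\zeta\cdot s_{2m}(E)$. It follows that every symmetric form on $\Pi$ is some $q_D$, and that $q_\eta$ is indefinite. In a suitable rational basis, and for a suitable $D$, we therefore have
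$$q_\eta=\begin{pmatrix}u&0\\0&-v\end{pmatrix},\qquad q_D=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad u,v>0.$$
Take a rational $\epsilon>0$ such that $\eta+\epsilon D$ is ample, and put $\lambda=1+\epsilon/\sqrt{-uv}$. The form $q_{\eta+\epsilon D}-\lambda q_\eta$ has a nonzero kernel. By (1) and (2), a vector in this kernel contradicts Lemma \ref{lem-eigen}.
\end{proof}

\begin{cor}\label{cor-sign}
Let $Z$ have dimension $d\ge2m$, let $L$ be ample, and let $x\in A^m(Z)$ satisfy $L^{d-2m+1}x=0$.
\begin{enumerate}
\item We have $(-1)^mx^2L^{d-2m}\ge0$.
\item Suppose that $d=2m+1$ and that $xy\ne0$ for some $y\in A^{m+1}(Z)$ with $Ly=0$. Then the inequality is strict.
\end{enumerate}
\end{cor}

\begin{proof}
We may assume $m\ge1$. Let $\iota:Z'\to Z$ be a smooth complete intersection of multiples of $L$, of dimension $2m$. By weak Lefschetz, $\iota_*$ is injective on $H^{2m+2}(Z')$. So $L\iota^*x=0$, and the first part follows.

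For the second part, take $E$ as in \eqref{eq-bundle}, of rank $r>m$. For large $a$, the locus $Y$ where $r-m$ general sections of $E(aL)$ are dependent is smooth of dimension $m$, because the next degeneracy locus has codimension $2m+4>d$; see \cite{Kl69}. Its class is $c_{m+1}(E(aL))=c'y+c''L^{m+1}$ with $c'\ne0$. As $2\dim Y<d$, we can choose the smooth divisor $Z'\in|bL|$ to contain $Y$, by \cite{KA}. The class $y'=[Y]-(c''/b)L^m$ on $Z'$ satisfies $\iota_*y'=c'y$. Hence $Ly'=0$ and $\iota^*x\cdot y'\ne0$. The intersection form is semidefinite on the span of $\iota^*x$ and $y'$, so $(\iota^*x)^2\ne0$.
\end{proof}

Recall that the K\"unneth projectors are algebraic over $k$ \cite{KM}. The inverse of the Lefschetz isomorphism $H^1(Z)\to H^{2d-1}(Z)$ is algebraic, and the dual Lefschetz operator $\Lambda$ is algebraic on products of curves and surfaces \cite[\S2 and Appendix]{Kl68}.

\begin{prop}\label{prop-sc}
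Let $W$ be a product of surfaces, and let $\dim Z\le3$. Let $L=L_W+L_Z$ be a sum of ample classes on the two factors. Then $\bar A^*(W\times Z)$ satisfies the hard Lefschetz theorem and the Hodge index theorem for $L$. That is, with $d=\dim(W\times Z)$ and $2m\le d$, the map $L^{d-2m}:\bar A^m\to\bar A^{d-m}$ is bijective, and $(-1)^mx^2L^{d-2m}>0$ for every nonzero $x\in\bar A^m$ with $L^{d-2m+1}x=0$.
\end{prop}

\begin{proof}
It suffices to find a graded subspace $A'\subset A^*(W\times Z)$ which is stable under $L$ and $\Lambda$ and maps onto $\bar A^*(W\times Z)$. Indeed, the kernel is then the radical of the intersection form on $A'$, and is stable under $L$ and $\Lambda$. So the quotient satisfies hard Lefschetz, and its primitive classes lift to primitive classes. On these, the form is nondegenerate, and it is semidefinite by Corollary \ref{cor-sign}(1).

If $\dim Z\le2$, take $A'=A^*(W\times Z)$. If $\dim Z=3$, write
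$$H^*(Z)=H'\oplus H^2_{\rm prim}\oplus L_ZH^2_{\rm prim},\qquad H'=\BQ_\ell[L_Z]\oplus H^{\rm odd}(Z).$$
By the facts just recalled, the three projectors are algebraic, and $\Lambda_Z$ is algebraic on $H'$. Let $A^*(W\times Z)=A_0\oplus A_1\oplus A_2$ be the resulting decomposition. The space $A'=A_0\oplus A_1\oplus L_ZA_1$ is stable under $L$ and $\Lambda=\Lambda_W+\Lambda_Z$. We must show that $L_Z:\bar A_1\to\bar A_2$ is surjective. These spaces are finite-dimensional and dual to each other, so we may prove injectivity instead.

The kernel is stable under $\Lambda_W$. If it is nonzero, it contains a numerically nontrivial class $x\in H^j_{\rm prim}(W)\otimes H^2_{\rm prim}$ for some $j$. Put $w=\dim W$. There is an algebraic class $y\in H^j_{\rm prim}(W)\otimes L_ZH^2_{\rm prim}$ with $xyL_W^{w-j}\neq0$. Let $W_j\subset W$ be a smooth complete intersection of multiples of $L_W$ of dimension $j$, or a point if $j=0$. On $W_j\times Z$, the class $L_W$ kills $x$ and $y$, so $L^2x=0$ and $Ly=0$. Corollary \ref{cor-sign}(2) gives $x^2L_ZL_W^{w-j}\ne0$. This contradicts the numerical triviality of $L_Zx$.
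\end{proof}

\section{Integral models}

In \S3--5, $R$ is the strict henselization of the ring of integers of a number field at a finite place. Let $F$ be its fraction field and $k$ its residue field. Let $\iota$ and $j$ be the inclusions of the closed and generic points of $\Spec R$. Models are flat and projective over $R$. A class $\bar\alpha\in\Ch^i(\CX)$ on a regular model is \emph{flat} if it has degree zero on every $i$-dimensional cycle of $\CX_k$.

Let $\CM$ be the category of pure motives over $k$, with rational coefficients, modulo $\ell$-adic homological equivalence. Let $\bar\CM$ be the category of numerical motives. Both are graded by the K\"unneth projectors. By Jannsen \cite{Ja}, $\bar\CM$ is abelian and semisimple, and numerically trivial endomorphisms in $\CM$ are nilpotent. So direct sum decompositions and isomorphisms lift from $\bar\CM$ to $\CM$.

Let $\DM(S)$ be the category of constructible motives over $S$ with rational coefficients, with its six operations \cite{Ay14,CD}. Put $M\tw i=M(i)[2i]$, and write $h(X)=f_*\one$ for a variety with structure map $f$. For regular $\CX$, we have $\Hom_{\DM(\CX)}(\one,\one\tw i)=\Ch^i(\CX)$. We use the following properties of the Chow weight structure \cite{Bo,He}.
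\begin{enumerate}
\item If $f$ is projective with regular source, then $f_*\one\tw i[r]$ has weight $r$. Proper direct images preserve weights, and $\iota^!$ preserves weights $\ge0$.
\item There are no nonzero morphisms from weights $\le r$ to weights $>r$. Every object $C$ lies in a triangle $C'\to C\to C''$, with $C'$ of weights $\le0$ and $C''$ of weights $\geq1$. If $C\in\DM(k)$ has weights $\ge0$, then $C'$ is a Chow motive.
\item There is an exact weight complex functor $t:\DM(k)\to K^b(\CM)$ extending the natural functor on Chow motives. It is symmetric monoidal \cite{Ao}. If $C$ has a finite filtration by increasing weights with graded pieces $C^a[-a]$, where the $C^a$ are Chow motives, then $t(C)$ is the complex $C^\bullet$.
\item There is a spectral sequence $E_1^{a,b}=H^b(t(C)^a)\Rightarrow H^{a+b}(C)$, functorial from $E_2$ on.
\end{enumerate}
Let $t^a(C)\in\bar\CM$ denote the $a$-th cohomology of $t(C)$, taken after passing to numerical equivalence. Thus $t^0(C)=0$ if $C$ has weights $\ge1$.

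Put $\chi=\iota^*j_*$. Let $X$ be smooth and projective over $F$. A cycle $\alpha\in\Ch^i(X)$ is a morphism $\one\to M:=h(X)\tw i$. Applying $t^0$ to $\one\to\chi\one\to\chi M$, we get its \emph{obstruction}
$$o(\alpha)\in\Hom_{\bar\CM}(\one,t^0(\chi M)).$$

\begin{prop}\label{prop-flat}
If $o(\alpha)=0$, then $\alpha$ has a flat extension to every regular model of $X$.
\end{prop}

\begin{proof}
Let $f:\CX\to\Spec R$ be a regular model, and put $\CN=f_*\one\tw i$. Any extension of $\alpha$ is a morphism $\bar\alpha:\one\to\CN$. Localization gives an exact sequence
$$t^0(\iota^!\CN)\lra t^0(\iota^*\CN)\lra t^0(\chi M),$$
in which $t^0(\iota^*\bar\alpha)$ maps to $o(\alpha)=0$. Since $\iota^!\CN$ has weights $\ge0$, there is a morphism $P\to\iota^!\CN$ from a Chow motive which is surjective on $t^0$. By semisimplicity, $t^0(\iota^*\bar\alpha)$ lifts to a numerical morphism $\one\to P$. Choose a cycle representing this morphism. We obtain $\one\to\iota^!\CN$, and then by adjunction
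$$\beta:\one\lra\iota_*\one\lra\CN.$$
The class $\beta\in\Ch^i(\CX)$ vanishes on $X$, and $t^0(\iota^*(\bar\alpha-\beta))=0$.

Let $Z\to\CX_k$ be a morphism from a smooth projective variety. The pull-back of $\bar\alpha-\beta$ to $Z$ is the composite $\one\to\iota^*\CN\to h(Z)\tw i$, so it is numerically trivial. Taking for $Z$ an alteration \cite{dJ} of an $i$-dimensional subvariety, we see that $\bar\alpha-\beta$ is flat.
\end{proof}

\begin{remark}[Functoriality]\label{rem-fun}
Correspondences are morphisms in $\DM(F)$, so they preserve the vanishing of $o$. This vanishing may also be checked over a finite extension $F'$. Indeed, let $g:\Spec F'\to\Spec F$. Then $M$ is a direct summand of $g_*g^*M$, and $\chi g_*$ is the functor $\chi$ of $F'$ by proper base change.
\end{remark}

\section{Nearby cycles}

Let $\CU\subset\DM(F)$ be the smallest full subcategory which contains $h(X)$ for all $X$ with a strictly semistable model, and is stable under sums, summands, tensor products, and the twists $\tw i$. Any finite set of Chow motives lies in $\CU$ after a finite extension of $F$. This follows from de Jong's theorem \cite{dJ} and the fact that strict semistability can be restored by blow-ups after base change \cite{Ha}.

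We use the following properties of Ayoub's unipotent nearby motive functor $\Upsilon:\CU\to\DM(k)$; see \cite[\S\S3.3--3.6]{Ay07} and \cite[\S\S10--11]{Ay14}.
\begin{enumerate}
\item $\Upsilon$ is symmetric monoidal and commutes with twists. The $\ell$-adic cohomology of $\Upsilon M$ is naturally the geometric cohomology of $M$.
\item There is a natural triangle $\chi M\to\Upsilon M\overset N\to\Upsilon M(-1)$, and $N$ acts on a tensor product by $N\otimes1+1\otimes N$.
\item Let $\CX$ be a strictly semistable model of $X$, with special fiber $Y=\bigcup_uY_u$. Then $\Upsilon h(X)$ and $N$ are the direct images of an object $\psi\in\DM(Y)$ and a morphism $N:\psi\to\psi(-1)$. These realize to $R\psi\BQ_\ell$ and the logarithm of monodromy. The restriction of $\psi$ to $Y_u$ is the direct image of $\one$ from $Y_u\setminus\bigcup_{v\ne u}Y_v$.
\end{enumerate}
The K\"unneth formula \cite[Th\'eor\`eme 10.19]{Ay14} is stated for the total nearby motive. This contains $\Upsilon$ as a direct summand \cite[Theorem C]{Pr} and agrees with it on semistable varieties, hence on $\CU$. For the tensor structure on the pairs $(\Upsilon M,N)$, see also \cite{BGV}.

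For $M\in\CU$, put
$$\Phi(M)=t(\Upsilon M)\in K^b(\CM),\qquad \sH^a(M)=t^a(\Upsilon M)\in\bar\CM.$$
Let $\sH^{a,b}(M)$ be the part of $\sH^a(M)$ of K\"unneth degree $b$. We call $a+b$ its \emph{total degree}. We write $X$ for $h(X)$ in these notations. The functors $\Phi$ and $\sH^*$ are monoidal, and $N$ maps $\sH^{a,b}$ to $\sH^{a+2,b-2}\tw{-1}$.

For a strictly semistable model, put $Y_I=\bigcap_{u\in I}Y_u$ and $Y^{(r)}=\coprod_{|I|=r}Y_I$. Define a complex in $\CM$ by
$$C^a=\bigoplus_{p,q\ge0,\ q-p=a}h(Y^{(p+q+1)})\tw{-p}.$$
Its differential is the signed sum of restriction and Gysin maps which appears in the spectral sequence of Rapoport and Zink \cite{RZ}, \cite[\S2]{Sa}. The following comparison is the expected one; compare \cite[\S5]{BGV}.

\begin{prop}\label{prop-rz}
The complex $C^\bullet$ represents $\Phi(X)$, and the weight spectral sequence of $\Upsilon h(X)$ is that of Rapoport and Zink. On $\sH^*(X)$, the operator $N$ is induced by the identity maps between the common summands of $C^a$ and $C^{a+2}\tw{-1}$. A divisor class on $X$ acts by intersecting each term with any extension to $\CX$.
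\end{prop}

\begin{proof}
Order the components of $Y$. By localization, $\psi$ is an iterated extension of the extensions by zero of its restrictions to the sets $Y_u\setminus\bigcup_{v<u}Y_v$. By property (3) and purity, the $u$-th piece is an iterated extension of the objects
$$\one_{Y_I}(-p)[-p-q],$$
where $I$ consists of $u$, of $p$ indices larger than $u$, and of $q$ indices smaller than $u$. Each pair $(I,p)$ with $0\le p<|I|$ occurs exactly once, and has weight $p-q$. An extension of pure objects splits if the weight of the subobject is at least that of the quotient. So we can reorder the pieces to obtain a filtration $W_\bullet$ of $\psi$ in which $\gr^W_r$ is the direct sum of the pieces with $p-q=r$. By orthogonality of weights, $N$ lifts to compatible maps $W_r\to W_{r-2}(-1)$.

After a shift by $\dim X$, the realization of $W_\bullet$ is a filtration of $R\psi\BQ_\ell$ by perverse sheaves. By \cite[\S2]{Sa}, the monodromy filtration has the same graded pieces. The two filtrations are then equal. Indeed, let $s$ be the largest index. Then $N^s$ factors through $\gr^W_s\to\gr^W_{-s}(-s)$, and this map is an isomorphism by a count of lengths. This determines $W_{s-1}$ and $W_{-s}$, and we continue by induction on $W_{s-1}/W_{-s}$.

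A connected stratum occurs at most once in each graded piece. So our identification of the graded pieces differs from that of \cite{Sa} by a scalar in $\BQ_\ell^\times$ on each summand. In \cite{Sa}, the nonzero entries of the differential and of $N$ are, up to sign, restriction, Gysin, or identity maps. In each such position, the corresponding group of morphisms in $\DM(Y)$ is the rational line spanned by that map. Thus the scalars of two summands joined by a nonzero entry have a rational ratio. After rescaling our summands by rational numbers, we get the formulas of \cite{Sa}. Now push forward to $\Spec k$.

Finally, a divisor class on $\CX$ acts naturally on all objects of $\DM(Y)$. It therefore acts on the filtration, and by intersection on the graded pieces.
\end{proof}

In particular, the weight spectral sequence of $\Upsilon M$ degenerates at $E_2$ for $M=h(X)$, by \cite{RZ}. By the K\"unneth formula and passage to summands, it does so for all $M\in\CU$.

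\begin{prop}\label{prop-wm}
Let $X$ be a product of varieties of dimension at most three with strictly semistable models. For every $a\geq0$, the map
$$N^a:\sH^{-a}(X)\lra\sH^a(X)\tw{-a}$$
is an isomorphism.
\end{prop}

\begin{proof}
By the Clebsch--Gordan formula, this property is stable under tensor products. So we may assume that there is one factor. For $a\ne0$, the strata occurring in $C^a$ have dimension at most two. By semisimplicity, it suffices to prove the assertion after applying $\bigoplus_r\Hom(h(W)\tw r,-)$ for every surface $W$ over $k$. This functor turns $C^\bullet$ into the complex $E$ with
$$E^a=\bigoplus_{q-p=a}\bar A^*(W\times Y^{(p+q+1)}).$$

We apply the theorem of Deligne and M.~Saito in the form given in \cite[\S4]{GN}. It says that the cohomology of a polarized bigraded Lefschetz module, for a self-adjoint differential of bidegree $(1,1)$ commuting with both Lefschetz operators, is again a bigraded Lefschetz module. Here the two gradings are $a$ and the cohomological degree measured from the middle. The two operators are $N$ and $L_W+\eta$, with $\eta$ ample on the model. The pairing is the signed sum of the intersection pairings on the strata. As shown in \cite{GN,BGS}, the compatibilities with the differential follow from the projection formula, and the Lefschetz and polarization conditions amount to the hard Lefschetz and Hodge index theorems for each $\bar A^*(W\times Y_I)$. These hold by Proposition \ref{prop-sc}.
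\end{proof}

Proposition \ref{prop-wm} is not the weight--monodromy conjecture, because a differential may lose rank modulo numerical equivalence. We now locate the places where this can happen. Call a complex in $\CM$ \emph{minimal} if its differential is numerically trivial. By cancelling summands on which the differential is an isomorphism, we see that every bounded complex is homotopy equivalent to a minimal direct summand. If $P^\bullet$ is minimal and represents $\Phi(M)$, then $P^{a,b}$ is a lift of $\sH^{a,b}(M)$ to $\CM$.

A motive is \emph{Tate} if it is a sum of twists of $\one$. It is \emph{of curve type} if it is a summand of a sum of twists of motives of curves. It is \emph{of surface type} if the same holds with products of surfaces.

\begin{prop}\label{prop-min}
Let $X$ have a strictly semistable model, and let $P^\bullet$ be a minimal summand of $C^\bullet$ as above.
\begin{enumerate}
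\item If $\dim X\le2$, the differential of $P^\bullet$ is zero.
\item If $\dim X=3$, write $P^{0,4}$ as the sum of a Tate motive and a motive $U$ with no Tate summand. Then the differential factors through $P^{1,2}\oplus U$.
\end{enumerate}
\end{prop}

\begin{proof}
Homological and numerical equivalence agree on the product of a curve and a surface \cite[\S2]{Zh21}. So a numerically trivial morphism, in either direction, between a motive of curve type and a twist of the motive of a surface is zero. If $\dim X\le2$, the only summand of $C^\bullet$ which may fail to be of curve type is $h^2(Y^{(1)})$. This proves the first part.

Let $\dim X=3$. The summands which may fail to be of curve type are $h^b(Y^{(1)})$ in $C^{0,b}$ for $b=2,3,4$, and the twists of $h^2(Y^{(2)})$ in $C^{1,2}$ and $C^{-1,4}$. Write $d^{a,b}$ for the differential on $P^{a,b}$. The motives $C^{-1,2}$ and $C^{1,4}$ are Tate. So the components of $d^{-1,2}$ and $d^{0,4}$ involving $Y^{(1)}$ are given by numerically trivial divisors, and both maps vanish. This leaves
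$$d^{0,2},\qquad d^{-1,4},\qquad d^{-1,3},\qquad d^{0,3}.$$
The projection of $d^{-1,4}$ to the Tate summand of $P^{0,4}$ vanishes by the first paragraph.

The weight--monodromy conjecture holds for surfaces \cite{RZ,dJ}. It therefore holds for $H^2(X_{\bar F})$, which is a summand of the cohomology of a hyperplane section, and for its dual $H^4(X_{\bar F})$. The dimension of the cohomology of a motive depends only on its numerical class. By Proposition \ref{prop-wm}, we get
\begin{align*}
\dim H^*(P^{-1,3})&=\dim H^*(P^{1,1})=\dim E_2^{1,1}=\dim E_2^{-1,3},\\
\dim H^*(P^{1,3})&=\dim H^*(P^{-1,5})=\dim E_2^{-1,5}=\dim E_2^{1,3}.
\end{align*}
Hence $d^{-1,3}=0$ and $d^{0,3}=0$.
\end{proof}

\section{Homologically trivial cycles}

Let $X=X_1\times\cdots\times X_r$ be of dimension $n$ over $F$, where each factor has dimension at most three or is an abelian variety. Let $\alpha\in\Ch^i(X)^0$. By Remark \ref{rem-fun}, we may extend $F$ freely. An abelian variety is dominated by a product of curves of the same dimension. So there is a generically finite morphism $X'\to X$ from a product of geometrically connected varieties of dimension at most three with strictly semistable models. The motive $h(X)$ is a summand of $h(X')$, and $o(\alpha)$ vanishes if the obstruction of the pull-back does.

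For $M=h(X)\tw i$, the monodromy triangle gives an exact sequence
$$\sH^{-1}(M)\overset N\lra\sH^1(M)\tw{-1}\lra t^0(\chi M)\lra\sH^0(M).$$
The first map is an isomorphism by Proposition \ref{prop-wm}. Therefore $o(\alpha)=0$ if and only if the class
$$c(\alpha):=\sH^0(\alpha):\one\lra\sH^0(M)$$
is zero.

Let $P^\bullet$ be a minimal complex representing $\Phi(M)$. Then $\Phi(\alpha)$ is a morphism $\one\to P^0$ lifting $c(\alpha)$. Since $\alpha$ is homologically trivial and the weight spectral sequence degenerates at $E_2$, we have
\begin{equation}\label{eq-bd}
\text{the cohomology class of $\Phi(\alpha)$ lies in }d\,H^*(P^{-1}).
\end{equation}

\begin{lem}\label{lem-comp}
Assume $X=X'$. Decompose $\sH^*(X)=\bigotimes_s\sH^*(X_s)$ according to the bidegrees and the splittings in Proposition \ref{prop-min}. When $\dim X_s=3$, call the summands $\sH^{1,2}(X_s)$ and $U_s\subset\sH^{0,4}(X_s)$ exceptional.
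\begin{enumerate}
\item Every component of $c(\alpha)$ with no exceptional factor vanishes.
\item If all components with the factor $\sH^{-1,4}(X_s)$ vanish, then so do all components with the factor $\sH^{1,2}(X_s)$.
\end{enumerate}
\end{lem}

\begin{proof}
Take for $P^\bullet$ the twisted tensor product of the minimal complexes of the factors. The first part then follows from \eqref{eq-bd} and Proposition \ref{prop-min}.

For the second part, write $X=X_s\times X''$. Let $c^{a,b}$ be the component of $c(\alpha)$ in $\sH^{a,b}(X_s)\otimes\sH^{-a}(X'')\tw i$. By naturality, $Nc(\alpha)=0$. Hence
$$(N\otimes1)c^{-1,4}+(1\otimes N)c^{1,2}=0.$$
The operator $N$ is injective on $\sH^{-1}(X'')$ by Proposition \ref{prop-wm}.
\end{proof}

\begin{prop}\label{prop-codim}
If $i\le2$ or $i\ge n-1$, then $o(\alpha)=0$.
\end{prop}

\begin{proof}
We may assume $X=X'$. By Proposition \ref{prop-rz}, the total degrees in $\sH^*(X_s)$ lie between $0$ and $2\dim X_s$, and the two extreme parts are Tate. In each component of $c(\alpha)$, the total degrees add up to $2i$.

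Consider a component with a factor $U_s$, which has total degree $4$. Then $i=2$ or $i=n-1$, and all the other factors have extreme degree. This component vanishes because $U_s$ has no Tate summand.

A factor of total degree $3$ from a threefold $X_s$ can occur only if $i=2$. The other total degrees then add up to $1$, so no other factor is exceptional. By Lemma \ref{lem-comp}, the components with the factor $\sH^{-1,4}(X_s)$ vanish, and then so do those with the factor $\sH^{1,2}(X_s)$. All remaining components vanish by Lemma \ref{lem-comp}(1).
\end{proof}

A cycle $\alpha$ is \emph{smash-nilpotent} if $\alpha^{\boxtimes m}=0$ in $\Ch^*(X^m)$ for some $m$. A Chow motive is \emph{finite-dimensional} if it is a sum $M^+\oplus M^-$ with $\bigwedge^mM^+=0$ and $\mathrm{Sym}^mM^-=0$ for some $m$.

\begin{prop}\label{prop-nil}
If $\alpha$ is smash-nilpotent, or if it factors through a finite-dimensional summand $M_0$ of $h(X)\tw i$, then $o(\alpha)=0$.
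\end{prop}

\begin{proof}
If $c(\alpha)\ne0$, then it is a split monomorphism, and so are its tensor powers $c(\alpha^{\boxtimes m})$. This proves the first case.

By \cite{Ja}, $\bar\CM$ becomes Tannakian after the usual change of signs. Composing $\sH^*$ with a fiber functor gives a tensor functor to super vector spaces. It sends $\sH^{a,b}(M_0)$ to a space of dimension $\dim H^*(P^{a,b})$, where $P^\bullet$ is a minimal complex for $M_0$. Any tensor functor to super vector spaces sends $M_0^+$ to an even space and $M_0^-$ to an odd space. The total dimension of the image of $M_0$ is therefore determined by the traces of the two projectors, and does not depend on the functor. Comparing with $\ell$-adic cohomology, we find that $H^*(P^\bullet)$ has the same dimension as its cohomology $E_2$. So $d=0$, and \eqref{eq-bd}, applied to $M_0$, gives $c(\alpha)=0$.
\end{proof}

In the rest of this section, $X=T\times V$, where $T$ is a threefold and $V$ is a product of curves, surfaces, and abelian varieties. Then $\sH^*(V)$ is of surface type. We view $c(\alpha)$ as a morphism
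$$\sH^*(V)^\vee\tw{-i}\lra\sH^*(T).$$
Only $T$ contributes exceptional factors, so the two parts of Lemma \ref{lem-comp} give the following.

\begin{prop}\label{prop-one}
The image of $c(\alpha)$ lies in $\sH^{0,4}(T)$. It is of surface type and has no Tate summand. \qed
\end{prop}

\begin{cor}\label{cor-odd}
Let $\Gamma$ be a correspondence of degree zero on $V$ which kills $H^{2i-4}(V_{\bar F})$. Then $o((1\times\Gamma)_*\alpha)=0$.
\end{cor}

\begin{proof}
The class $c(\alpha)$ lies in $\sH^{0,4}(T)\otimes\sH^{0,2i-4}(V)\tw i$. By Proposition \ref{prop-min}(1), a minimal complex $P^\bullet$ for $V$ has zero differential. So $H^*(P^{0,2i-4})$ is a subquotient of $H^{2i-4}(V_{\bar F})$, and $\Gamma$ kills $P^{0,2i-4}$.
\end{proof}

\begin{defn}
A threefold $T$ is \emph{of hypersurface type} if, over a finite extension of the ground field, there is a big divisor class $L$ such that the morphism of Chow motives $L:h(T)\to h(T)\tw1$ factors through a sum of twists of motives of curves.
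\end{defn}

\begin{example}\label{ex-hyp}
Let $g:T\to Q$ be a smooth ample divisor in $\BP^4$, or in any smooth projective toric fourfold. The class of the normal bundle acts as $g^*g_*$. This factors through $h(Q)\tw1$, which is a Tate motive.

Next, let $T\to\BP^3$ be a cyclic cover branched along a smooth surface, and let $g:S\to T$ be the ramification divisor. The ample class $[S]$ acts as $g_*g^*$. The covering group fixes $S$ pointwise, so $g^*$ factors through the invariant summand $h(\BP^3)$ of $h(T)$.
\end{example}

\begin{prop}\label{prop-hyp}
If $T$ is of hypersurface type, then $o(\alpha)=0$.
\end{prop}

\begin{proof}
Since $\sH^*$ is monoidal, $\sH^{0,4}(T)$ is dual to a twist of $\sH^{0,2}(T)$. By Proposition \ref{prop-one}, it suffices to show that $\sH^{0,2}(T)$ has no simple summand $G$ which is of surface type but not Tate. Suppose that $G$ exists. It has even degree, so it is not of curve type. For a curve, $\sH^*$ is of curve type. Hence $L$ kills $G$.

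Let $g:T'\to T$ be an alteration with a strictly semistable model, with special fiber $Y$. As $g^*L$ is big, it extends to a class $\eta+D$ on the model, where $\eta$ is ample and $D$ is an effective horizontal $\BQ$-divisor. The term $C^{0,2}$ is the sum of $h^2(Y^{(1)})$ and a Tate motive. So the inclusion $G\subset\sH^{0,2}(T')$ lifts to a numerical cocycle $G\to h^2(Y^{(1)})$.

Choose a product of surfaces $W$, of dimension $w$, such that $G$ is a summand of a twist of $h(W)$. By the Lefschetz decomposition on $W$, we obtain a nonzero class
$$x=(x_u)\in\bigoplus_u\bar A^m(W\times Y_u)$$
which factors through this cocycle and is represented in $H^j_{\rm prim}(W)\otimes H^2(Y^{(1)})$, where $j+2=2m$. Its image in $\bar A^m(W\times Y^{(2)})$ under the signed restriction map is zero. Since $L$ kills $G$, the class $(\eta+D)x$ is in the image of the adjoint Gysin map. It follows that
\begin{equation}\label{eq-zero}
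\sum_u(-1)^mx_u^2\,(\eta+D)\,L_W^{w-j}=0.
\end{equation}

There is no nonzero numerical morphism from $G$ to a Tate motive. So $\eta^2x_u=0$, and $x_u$ is primitive for $L_W+\eta$. By Proposition \ref{prop-sc}, the contribution of $\eta$ to \eqref{eq-zero} is positive. Now let $\Sigma$ be a resolution of a component of $D|_{Y_u}$, with an ample class $L_\Sigma$. For the same reason, $L_\Sigma$ kills the pull-back of $x_u$ to $W\times\Sigma$, so this pull-back is primitive. By Pro\-po\-si\-tion \ref{prop-sc} again, the contribution of $D$ is nonnegative. This contradicts \eqref{eq-zero}.
\end{proof}

\begin{remark}\label{rem-left}
For an arbitrary threefold $T$, we do not know that the morphism in Proposition \ref{prop-one} vanishes. If it does not, then by \eqref{eq-bd} the differential $d^{-1,4}$ has a nonzero component with target of surface type. This component is a numerically trivial, but homologically nontrivial, cycle on a product of surfaces over $k$. So the general case of $T\times V$ would follow from the equality of homological and numerical equivalence on such products.
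\end{remark}

\section{Height pairings}

In this section, $K$ is a number field, and $X$ is smooth and projective of dimension $n$ over $K$. We say that $\alpha\in\Ch^i(X)^0$ satisfies the \emph{Beilinson--Bloch condition} if the following holds. For every smooth projective alteration $f:X'\to X$, including the identity, and for every regular flat projective model $\CX'$ of $X'$ over $\CO_K$, the class $f^*\alpha$ has an extension to $\CX'$ with degree zero on all vertical cycles of dimension $i$. Our main result is the following.

\begin{thm}\label{thm-main}
Let $X$ be a product of varieties of dimension at most three and of abelian varieties, and let $\alpha\in\Ch^i(X)^0$. Below, $T$ denotes a threefold, and $V$ denotes a product of curves, surfaces, and abelian varieties. Then $\alpha$ satisfies the Beilinson--Bloch condition in each of the following cases:
\begin{enumerate}
\item $i\le2$ or $i\ge n-1$; in particular, $X$ is the product of a curve and a threefold and $i$ is arbitrary;
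\item $X=T\times V$, and $T$ is of hypersurface type;
\item $X=T\times V$, and $\alpha$ is fixed by a correspondence of degree zero on $V$ which kills $H^{2i-4}(V_{\bar K})$;
\item $\alpha$ is smash-nilpotent;
\item $\alpha$ lies on a finite-dimensional summand of $h(X)$.
\end{enumerate}
\end{thm}

\begin{proof}
By Propositions \ref{prop-codim}, \ref{prop-nil}, \ref{prop-hyp} and Corollary \ref{cor-odd}, we have $o(\alpha)=0$ at every finite place of $K$. By Remark \ref{rem-fun}, the same is true of $f^*\alpha$.

Start with the Zariski closure in $\CX'$ of a cycle representing $f^*\alpha$. At a place where $\CX'$ is smooth, its restriction to the fiber is homologically trivial, hence numerically trivial. Finitely many places remain. At each of them, Proposition \ref{prop-flat} provides a cycle on the geometric fiber whose addition makes the closure flat there. The average of the Galois conjugates of this cycle has the same property, and is defined over the residue field. Adding these averages to the closure gives the required extension.
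\end{proof}

Suppose that $\alpha\in\Ch^i(X)^0$ and $\beta\in\Ch^{n+1-i}(X)^0$ both satisfy the Beilinson--Bloch condition. We define their height as in \cite[\S5]{Zh21}. By \cite{dJ}, there is an alteration $f:X'\to X$ with a regular model. Equip flat extensions of $f^*\alpha$ and $f^*\beta$ with Green currents of curvature zero, and put
$$\tw{\alpha,\beta}_\BB=\frac1{\deg f}\,(f^*\alpha)^\flat\cdot(f^*\beta)^\flat.$$
Two choices of $(f^*\alpha)^\flat$ differ by a vertical cycle and a harmonic form, and both are orthogonal to $(f^*\beta)^\flat$. Any two choices of $\CX'$ are dominated by a third, and flatness is stable under pull-back. So by the projection formula, the value does not depend on any choice.

\begin{cor}
The Beilinson--Bloch height pairing is unconditionally defined on
\begin{enumerate}
\item all homologically trivial cycles on the product of a curve and a threefold;
\item all homologically trivial cycles on $T\times V$, for $T$ of hypersurface type;
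\item $\Ch^2(X)^0\times\Ch^{n-1}(X)^0$, for every $X$ as in Theorem \ref{thm-main}.
\end{enumerate}
\end{cor}

\begin{example}
Let $T$ be any threefold and $V$ an abelian variety. Case (3) of Theorem \ref{thm-main} applies to the projector $(1-[-1]^*)/2$. So the pairing is defined, in every codimension, on the homologically trivial cycles on $T\times V$ which are odd under $1\times[-1]$.
\end{example}

\begin{example}[Arithmetic diagonals]
Let $T\subset\BP^4$ be a smooth hypersurface of degree $d$, with hyperplane class $H$. Let $f:S\to T$ be a morphism from a surface with $H^1(S_{\bar K})=0$, and let $\Gamma_f$ be its graph. By the K\"unneth formula, the cycle
$$\gamma=\Gamma_f-\frac1d\sum_{j=0}^2f^*H^j\boxtimes H^{3-j}\in\Ch^3(S\times T)$$
is homologically trivial. It is the analogue, one dimension higher, of the arithmetic diagonal in \cite[\S6]{Zh21}. By Example \ref{ex-hyp} and Theorem \ref{thm-main}(2), its height $\tw{\gamma,\gamma}_\BB$ is defined.
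\end{example}

\end{document}
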